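\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calM}{{\mathcal M}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\an}{{\mathrm{an}}}
\newcommand{\qf}[1]{\langle #1\rangle}
\newcommand{\defi}[1]{\textsf{#1}}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\N}{N}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\Real}{Re}
\numberwithin{equation}{section}

\title{Pythagoras numbers in transcendence degree three via analytic descent}
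\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Work of Pourchet and Benoist shows that five squares suffice to express any sum of squares in a field of transcendence degree $1$ over $\Q$. In transcendence degree $d\geq2$, Colliot-Th\'el\`ene and Jannsen obtained the bound $2^{d+1}$. We prove that eight squares suffice in every field of transcendence degree $3$ over $\Q$, and that this is optimal. The proof solves quadratic equations over fields of real analytic functions and then descends by a norm argument.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a field of characteristic $0$. The \defi{Pythagoras number} $p(K)$ is the least $r$ such that every sum of squares in $K$ is a sum of $r$ squares. The field is \defi{nonreal} if $-1$ is a sum of squares, and its \defi{level} $s(K)$ is then the least number of squares needed to express $-1$. By Artin's solution of Hilbert's 17th problem, the sums of squares in the function field of a variety over $\Q$ are the functions that are nonnegative at the smooth real points where they are defined. The quantitative form of Hilbert's problem over $\Q$ therefore leads to two questions.
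\begin{enumerate}
\item How large can $p(K)$ be when $K$ has transcendence degree $d$ over $\Q$?
\item To what extent is $p(K)$ controlled by levels in smaller transcendence degree?
\end{enumerate}

For $d=0$ the answer to the first question is $4$, by Siegel's theorem. For $d=1$ it is $5$. Pourchet~\cite{Pourchet} treated rational function fields in 1971, but arbitrary curves took much longer: Pop~\cite{Pop} obtained the bound $6$, and Benoist~\cite{Benoist} reached $5$ in 2025. For $d\geq2$ one has $p(K)\leq2^{d+1}$. This is due to Colliot-Th\'el\`ene and Jannsen~\cite{CTJ,Jannsen}, and it rests on the Milnor conjecture and a cohomological Hasse principle. Its optimality is recorded as an open problem in~\cite[\S1.1]{Benoist}. In the other direction, Pourchet's result and a theorem of Cassels~\cite{Cassels} give $p(\Q(x_1,\dots,x_d))\geq d+4$. Thus for $d=3$ these results place the answer between $7$ and $16$.

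The second question has a classical answer for fields of the form $F(t)$ with $F$ real. If $r\geq 2$ is a power of $2$, Pfister proved that $p(F(t))\leq r$ exactly when all finite nonreal extensions of $F$ have level less than $r$; see~\cite[Ch.~XI]{Lam}. His argument uses division of polynomials and does not apply to general function fields.

In this paper, we answer the first question for $d=3$.

\begin{theorem}\label{thm:main}
Every field $K$ of transcendence degree at most $3$ over $\Q$ satisfies $p(K)\leq8$. Equality holds for the function field of the threefold over $\Q$ defined by
\begin{equation}\label{eq:example}
x_1^2+y_1^2=t,\qquad x_2^2+y_2^2=-(t+4)(4t+15).
\end{equation}
\end{theorem}

The upper bound comes from a criterion of Pfister's type in which $K$ need not be the function field of a ruled variety.

\begin{theorem}\label{thm:criterion}
Let $d\geq3$, and let $r\geq2d+2$ be a power of $2$. The following are equivalent.
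\begin{enumerate}
\item[(a)] Every nonreal field of transcendence degree less than $d$ over $\Q$ has level less than $r$.
\item[(b)] Every field $K$ of transcendence degree at most $d$ over $\Q$ satisfies $p(K)\leq r$.
\end{enumerate}
Both statements hold if $(d,r)=(3,8)$, and both hold if $r\geq3d$.
\end{theorem}

For example, sixteen squares suffice up to transcendence degree $5$, and the bound $2^{d+1}$ is not optimal for any $d\geq3$. We do not determine the optimal bound for $d\geq4$. When $(d,r)=(3,8)$, statement (a) concerns surfaces over number fields. Jannsen and Sujatha~\cite{JS} established it for a large class of surfaces; we need it for all of them, and include a proof.

Our method is to fiber a variety in curves over a product of projective lines. The real locus of the base is a compact torus, and over the analytic functions on this torus the relevant equations can be solved using holomorphic line bundles. An approximation theorem of Coste, Ruiz and Shiota~\cite{CRS} makes the solution algebraic over a finite cover of the base. This cover has a distinguished real sheet, and we descend by taking the norm of a function that is negative on that sheet alone. As in~\cite{Pourchet,Benoist}, the arithmetic enters through simultaneous approximation at the real and dyadic places.

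\subsection*{Outline}
The descent argument is given in \S\ref{sec:descent}. In \S\ref{sec:analytic} we construct the analytic solutions, which yield bounds for levels and for functions satisfying a strong positivity condition. In \S\ref{sec:moving} we reduce an arbitrary sum of squares to such a function and prove Theorem~\ref{thm:criterion}. The example~\eqref{eq:example} is treated in \S\ref{sec:example}.

\subsection*{Notation}
We write $D_K(r)$ for the set of nonzero sums of $r$ squares in $K$, and $r\qf1$ for the corresponding quadratic form. We use the following standard facts~\cite[Ch.~IX--XI]{Lam}. An isotropic Pfister form is hyperbolic, and the nonzero values of a Pfister form are its similarity factors. In particular $D_K(r)$ is a group if $r$ is a power of $2$. The level of a nonreal field is a power of $2$. A form that is anisotropic over $K$ remains so over $K(t)$.

In \S\S\ref{sec:descent}--\ref{sec:moving}, $k$ is a number field and $\Sigma$ is its set of real embeddings. We assume $\Sigma\neq\emptyset$. This is harmless, since a field containing a totally imaginary number field has level at most $4$ and Pythagoras number at most $5$. For a $k$-scheme $Y$ and $v\in\Sigma$, put $Y_v=Y\times_{k,v}\R$, and let $\sigma$ denote complex conjugation on $Y_v(\C)$. For a function $u$ we set $u^*(y)=\overline{u(\sigma y)}$. We use the same notation for sections of vector bundles defined over $\R$, and call $u$ \defi{equivariant} if $u^*=u$.

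For $e\geq1$, let
\[
B_e=\Spec A_e=\bigl(\PP^1_k\setminus\{x^2+1=0\}\bigr)^e,\qquad F_e=\Frac A_e=k(x_1,\dots,x_e).
\]
For each $v$, the real locus of $B_{e,v}$ is the torus $\TT^e=\PP^1(\R)^e$. If $Y$ is finite over $B_e$, we let $T_v(Y)\subset Y_v(\C)$ be the inverse image of $\TT^e$. It is a compact semialgebraic set of dimension at most $e$, stable under $\sigma$, with fixed locus $Y_v(\R)$.

\section{Descending from analytic functions}\label{sec:descent}

In this section, we show how isotropy of a Pfister form over real analytic functions gives information over the original field. We first need a version of the Weierstrass approximation theorem.

\begin{lemma}\label{lem:approx}
Let $Y$ be finite over $B_e$, and let $E$ be a vector bundle on $Y$. For each $v\in\Sigma$, let $u_v$ be a continuous equivariant section of $E$ over $T_v(Y)$. Then the $u_v$ can be approximated simultaneously and uniformly by a single element of $\HH^0(Y,E)$.
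\end{lemma}

\begin{proof}
Fix $v$, a metric on $E$, and $\varepsilon>0$. The reduced fiber over $b\in\TT^e$ is a finite subscheme of the affine scheme $Y_v$. Hence some $u_b\in\HH^0(Y_v,E)$ agrees with $u_v$ on this fiber. By properness, $|u_b-u_v|<\varepsilon$ over a neighborhood of $b$ in $\TT^e$. Choose a finite partition of unity $(\chi_b)$ subordinate to these neighborhoods. Then $\sum\chi_bu_b$ is within $\varepsilon$ of $u_v$, and the Stone--Weierstrass theorem allows us to approximate each $\chi_b$ by an element of $A_e\otimes_{k,v}\R$. Thus $u_v$ is approximated by an element of $\HH^0(Y,E)\otimes_{k,v}\R$. Weak approximation in a finite-dimensional $k$-subspace of $\HH^0(Y,E)$ finishes the proof.
\end{proof}

Let $\calA$ be the ring of real analytic functions on $\TT^e$, and let $\calM$ be its fraction field. The ring $\calA$ is integrally closed, because the rings of analytic germs are. Each $v\in\Sigma$ gives an embedding $F_e\hookrightarrow\calM$. If $K/F_e$ is a finitely generated regular extension, that is, the function field of a geometrically integral $F_e$-variety, we put
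\[
K_v^{\an}=\Frac(K\otimes_{F_e,v}\calM).
\]

Recall that a \defi{Nash function} is a semialgebraic real analytic function. The theorem of Coste, Ruiz and Shiota~\cite{CRS} states that, on a compact Nash manifold, every analytic solution of a finite system of Nash equations can be approximated by Nash solutions.

\begin{prop}\label{prop:descent}
Let $K/F_e$ be a finitely generated regular extension, and let $\psi$ be a Pfister form over $K$ that is isotropic over $K_v^{\an}$ for every $v\in\Sigma$. Then there is an $h\in A_e$, strictly positive on $\TT^e$ for every $v\in\Sigma$, such that $\psi\otimes\qf{1,h}$ is hyperbolic over $K$. If $e=1$, we may also require that $h\in D_{F_1}(4)$.
\end{prop}

\begin{proof}
Write $F=F_e$ and fix $v\in\Sigma$. We first make the isotropic vector algebraic. After clearing denominators, it has the form $\sum_jy_j\xi_j$, where the $\xi_j$ are vectors over $K$ that are linearly independent over $F$, and the $y_j\in\calA$ are not all zero. On expanding in an $F$-basis of $K$, the condition $\psi(\sum y_j\xi_j)=0$ becomes a finite system of quadratic equations in the $y_j$ with coefficients in $A_e$. By~\cite{CRS}, this system has a nonzero Nash solution on $\TT^e$.

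By the Artin--Mazur theorem~\cite[\S8.4]{BCR}, such a solution is given by polynomial functions on a semialgebraic open subset of a nonsingular real algebraic set, this subset projecting diffeomorphically onto $\TT^e$. Once the number and degrees of the polynomials describing these data are fixed, their existence is a first-order statement with coefficients in $v(k)$. By the Tarski--Seidenberg principle, we may choose the data over the real algebraic numbers. The $y_j$ are then algebraic over $F$. They generate a finite extension $F^{(v)}\subset\calM$ of $F$, and $\psi$ is hyperbolic over the field $K\otimes_FF^{(v)}$.

Next we find the distinguished sheet. Let $A^{(v)}$ be the integral closure of $A_e$ in $F^{(v)}$, and put $Y=\Spec A^{(v)}$. Since $A^{(v)}\subset\calA$, we obtain an analytic section $\gamma\colon\TT^e\to Y_v(\R)$. Its image $\Gamma$ is compact. It is also open in $T_v(Y)$. Indeed, $Y_v(\C)$ is normal, so its germ at $\gamma(b)$ is irreducible of dimension $e$. The section $\gamma$ extends holomorphically near $b$, and its image is a closed analytic subgerm of dimension $e$, hence is the whole germ.

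By Lemma~\ref{lem:approx}, there is an $a_v\in A^{(v)}$ such that
\begin{equation}\label{eq:signs}
|a_v+1|<\tfrac12\ \text{ on }\Gamma,\qquad
|a_v-1|<\tfrac12\ \text{ on }\Bigl(\coprod_{w\in\Sigma}T_w(Y)\Bigr)\setminus\Gamma.
\end{equation}
Its norm $\N_{F^{(v)}/F}(a_v)$ lies in $A_e$. At a point of $\TT^e$ over which $Y$ is \'etale, this norm is the product of the values of $a_v$ on the fiber. Nonreal points occur in conjugate pairs and contribute positive factors. So the norm is negative for the embedding $v$ and positive for all other $w\in\Sigma$, with absolute value at least $2^{-[F^{(v)}:F]}$. By continuity, the same is true on all of $\TT^e$. Therefore
\[
h=-\prod_{v\in\Sigma}\N_{F^{(v)}/F}(a_v)
\]
is strictly positive on $\TT^e$ for every real embedding.

Each $a_v$ is a similarity factor of $\psi$ over $K\otimes_FF^{(v)}$, since $\psi$ is hyperbolic there. By Scharlau's norm principle~\cite[VII.4.3]{Lam}, norms of similarity factors are similarity factors. Hence $\psi\cong-h\psi$ over $K$, so $\psi\otimes\qf{1,h}$ is hyperbolic.

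Now suppose that $e=1$. Let each $a_v$ vary in a finite-dimensional $k$-subspace of $A^{(v)}$ containing $1$ and the element already chosen. For a fixed $n$, we then have $h=P(x)/(x^2+1)^n$, where $\deg P\leq2n$ and the coefficients of $P$ depend polynomially on the $a_v$. Conditions~\eqref{eq:signs} are open at the real places. By weak approximation, we may retain them while making each $a_v$ as close as we wish to $1$ at all dyadic places of $k$. Then $P$ is dyadically close to $-(x^2+1)^n$, so each of its roots is close to $i$ or $-i$.

Let $\ell$ be the residue field of an irreducible factor of $P$. By Krasner's lemma, every dyadic completion of $\ell$ contains $i$. The positivity of $h$ shows that $\ell$ has no real place. Hence $4\qf1$ is isotropic over $\ell$, by the Hasse--Minkowski theorem. The same holds over $k(i)$. It follows that $4\qf1\otimes\qf{1,-h}$ has trivial second residue at every closed point of the affine line. By Milnor's exact sequence~\cite[IX.3.1]{Lam}, its Witt class comes from $k$, and so equals that of $4\qf1\otimes\qf{1,-h(0)}$. This form is hyperbolic, because the totally positive number $h(0)$ is a sum of four squares in $k$. Thus $h\in D_F(4)$.
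\end{proof}

\section{Analytic computations on families of curves}\label{sec:analytic}

In this section, we verify the hypothesis of Proposition~\ref{prop:descent} in two situations. We begin by collecting the facts from analytic geometry that we use. Holomorphic objects on a compact set are always germs along that set.

\begin{lemma}\label{lem:analytic}
Let $Y$ be an integral $k$-variety with function field $K$, let $\pi\colon Y\to B_e$ be projective with geometrically integral generic fiber, and let $H$ be a $\pi$-ample line bundle. Fix $v\in\Sigma$ and put $N=\pi^{-1}(\TT^e)\subset Y_v(\C)$.
\begin{enumerate}
\item Given a holomorphic line bundle $\Lambda$ on $N$ and a finite subset of $N$, some $\Lambda\otimes H^n$ has a holomorphic section on $N$ that vanishes nowhere on this subset.
\item A rational trivialization of $H$ gives injections $\HH^0(N,H^n)\hookrightarrow K_v^{\an}\otimes_\R\C$. They are compatible with sums and products, and carry $*$ to complex conjugation.
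\item If the fibers of $\pi$ over $\TT^e$ have dimension at most $1$, then $\HH^2(N,\calO)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Under the Cayley transform, $\TT^e$ is the unit torus in $B_{e,v}(\C)\cong(\C^\times)^e$. It therefore has a basis of Stein neighborhoods, and Cartan's Theorems A and B apply to it. By~\cite{GR}, higher direct images of coherent sheaves under $\pi$ are coherent, and $\Lambda\otimes H^n$ is relatively generated along $N$ for suitable $n$. Now (1) follows from Theorem A, and (3) follows from Theorem B and the Leray spectral sequence.

By Theorem B and finite presentation, $\HH^0(\TT^e,M^{\an})=M\otimes_{A_e}\calA[i]$ for every finite $A_e$-module $M$, and this functor of $M$ is exact. Relative GAGA~\cite[XII, 4.2]{SGA} thus gives
\[
\HH^0(N,H^n)=\HH^0(Y,H^n)\otimes_{A_e}\calA[i].
\]
Since $\HH^0(Y,H^n)$ is torsion-free, it embeds in a free $A_e$-module. The right-hand side is therefore torsion-free over $\calA$, and injects into $K\otimes_{F_e}\calM(i)$. This proves (2).
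\end{proof}

An \defi{admissible variety} of dimension $d\geq2$ is an integral $k$-variety $X$ together with a finite surjective morphism $X\to(\PP^1_k)^d$ such that $k(X)/F_{d-1}$ is regular. Here $F_{d-1}$ is generated by the first $d-1$ coordinates. We write $U\subset X$ for the inverse image of $B_d$, which is affine, and we abbreviate $T_v(U)$ to $T_v$.

\begin{lemma}\label{lem:admissible}
Let $X_0$ be a smooth projective geometrically integral $k$-variety of dimension $d\geq2$. There is a birational morphism $X\to X_0$ with $X$ admissible.
\end{lemma}

\begin{proof}
Let $H$ be very ample and put $V=\HH^0(X_0,H^d)$. Vanishing on a given subvariety of positive dimension imposes at least $d+1$ linear conditions on $V$. Cutting by one section at a time, we see that the tuples in $V^d$ whose common zero locus is not finite have codimension at least $d+1$.

Choose $d$ general pairs $(s_j,s_j')$ in $V$. Since $(\PP^1)^d$ has dimension only $d$, any choice over $\overline k$ of one member from each of the $d$ pencils has finite intersection. Thus the closure $X$ of the graph of $(s_1/s_1',\dots,s_d/s_d')$ is finite over $(\PP^1)^d$, and surjects onto it. The field $k(X)$ is the function field of the curve $\{s_j=x_js_j',\ j<d\}$ over $F_{d-1}$. By Bertini's theorem, this curve is smooth and geometrically connected.
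\end{proof}

The first computation is a form of the classical Wiener--Hopf factorization along a circle.

\begin{prop}\label{prop:positive}
Let $X$ be admissible of dimension $d\geq2$, with function field $K$. If $g\in k[U]$ satisfies $\Real g>0$ on $T_v$ for every $v\in\Sigma$, then $g\in D_K(2d+2)$.
\end{prop}

\begin{proof}
Let $Y\subset X$ be the inverse image of $B_{d-1}\times\PP^1$, and let $H$ be the pullback of $\calO(2)$ from the last factor. Write $g=g_1/g_2$ with $g_1,g_2\in\HH^0(Y,H^m)$, where $g_2$ is the homogenization of $(x_d^2+1)^m$. Fix $v$, and apply the notation of Lemma~\ref{lem:analytic} to $Y\to B_{d-1}$.

Let $N_+$ and $N_-$ be the subsets of $N$ on which $x_d$ lies in the closed upper and lower hemisphere, respectively. They are exchanged by $\sigma$, and $N_+\cap N_-=T_v$. Near $T_v$, the principal square root $g^{1/2}$ is holomorphic, invertible and equivariant. Use it to glue the trivial bundles on $N_+$ and $N_-$ into a holomorphic line bundle $\Lambda$ on $N$. A section of $\Lambda^j\otimes H^n$ is thus a pair $s=(s_+,s_-)$ of sections of $H^n$ on $N_\pm$ such that
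\[
s_+=g^{j/2}s_-\quad\text{near }T_v.
\]
The pair $s^*=(s_-^*,s_+^*)$ is then a section of $\Lambda^{-j}\otimes H^n$. In particular, $E=(g_1,g_2)$ is a section of $\Lambda^2\otimes H^m$, and $EE^*=g_1g_2$.

Choose $y\in N$ and a section $s$ of some $\Lambda\otimes H^n$ that is nonzero at $y$ and $\sigma y$. Then $P=g_2ss^*$ and $Q=E(s^*)^2$ are sections of $H^{m+2n}$. We may take $y\in T_v$, so that $P\neq0$. Moreover,
\[
P^*=P,\qquad g_2QQ^*=g_1P^2.
\]
By Lemma~\ref{lem:analytic}(2), $g$ is a sum of two squares in $K_v^{\an}$.

Apply Proposition~\ref{prop:descent} with $e=d-1$ and $\psi=\qf{1,1}\otimes\qf{1,-g}$. We obtain a strictly positive $h\in A_{d-1}$ such that $g$ is a similarity factor, and hence a value, of $\qf{1,1}\otimes\qf{1,h}$. So
\[
g=a_1^2+a_2^2+h(a_3^2+a_4^2)\qquad\text{with }a_j\in K.
\]
If $d=2$, we may take $h$ to be a sum of $4=2d$ squares. If $d>2$, then $h$ is a sum of $2d$ squares by induction, applied to the admissible variety $(\PP^1)^{d-1}$. Multiplication by a sum of two squares preserves sums of $2d$ squares, so $g\in D_K(2d+2)$.
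\end{proof}

The second computation is a version in families of Witt's theorem~\cite{Witt} that $-1$ is a sum of two squares on a real curve without real points. It gives the first assertion below.

\begin{prop}\label{prop:level}
Let $n\geq2$, and let $K$ be a nonreal field of transcendence degree at most $n$ over $\Q$. If $n=2$, then $s(K)\leq4$. In general, $s(K)\leq3n+2$.
\end{prop}

\begin{proof}
We may pass to a finitely generated nonreal subfield and then adjoin variables. So assume that $K=k(X_0)$, where $X_0$ is smooth, projective and geometrically integral of dimension $n$ over a number field $k$. Since $K$ is nonreal, $X_{0,v}(\R)=\emptyset$ for all $v\in\Sigma$.

Suppose first that $n=2$. Let $H$ be very ample and put $V=\HH^0(X_0,H^3)$. Sections of $H^3$ separate $1$-jets at any two distinct points. For $y\in X_{0,v}(\C)$ we have $y\neq\sigma y$, so being singular at $y$ imposes six real conditions on $V\otimes_{k,v}\R$. As $y$ depends on four real parameters, the singular real sections form a closed semialgebraic cone of codimension at least $2$. A dense open set of real pencils therefore has no singular real member. By weak approximation, we can choose a general pencil over $k$ with this property for all $v$. It defines a family $Y\to B_1$ with function field $K$ whose fibers over $\TT^1$ are smooth connected curves.

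Fix $v$, let $N$ be as in Lemma~\ref{lem:analytic}, and put $G=\{1,\sigma\}$. Then $N$ is a closed connected oriented $3$-manifold, on which $\sigma$ acts freely and reverses orientation. Writing $\Z(1)=2\pi i\Z$, Poincar\'e duality on $N/G$ gives $\HH^3_G(N,\Z(1))\cong\Z$. By Lemma~\ref{lem:analytic}(3), we have $\HH^2_G(N,\calO)=\HH^2(N,\calO)^G=0$. The exponential sequence now shows that $\HH^2_G(N,\calO^\times)$ is torsion-free. Consider the exact sequence
\[
\HH^1(N,\calO^\times)^G\longrightarrow\HH^2\bigl(G,\HH^0(N,\calO^\times)\bigr)\longrightarrow\HH^2_G(N,\calO^\times).
\]
The class of $-1$ in the middle group is killed by $2$, so it comes from the group on the left. This means that there is a holomorphic line bundle $\Lambda$ on $N$ with an antiholomorphic lift $j$ of $\sigma$ such that $j^2=-1$. We also write $j$ for the induced maps on sections of $\Lambda^{\pm1}\otimes H^m$.

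Choose sections $u$ of $\Lambda\otimes H^m$ and $u'$ of $\Lambda^{-1}\otimes H^{m'}$ that are nonzero at a common point. Put $P=uu'$ and $Q=j(u)u'$. Then $P^*=j(u)j(u')$ and $Q^*=-u\,j(u')$, so
\[
PP^*+QQ^*=0,\qquad P\neq0.
\]
Thus $4\qf1$ is isotropic over $K_v^{\an}$. By Proposition~\ref{prop:descent}, there is an $h\in D_{F_1}(4)$ such that $4\qf1\otimes\qf{1,h}\cong8\qf1$ is hyperbolic over $K$. Hence $s(K)\leq4$.

For general $n$, choose an admissible $X\to X_0$. The involution $\sigma$ acts freely on $T_v$, which has dimension at most $n$. Since $S^n$ is $(n-1)$-connected, there is a continuous map $\lambda_v\colon T_v\to S^n\subset\R^{n+1}$ with $\lambda_v\circ\sigma=-\lambda_v$. The map $i\lambda_v$ is equivariant, and the squares of its coordinates sum to $-1$. By Lemma~\ref{lem:approx}, there are $w_0,\dots,w_n\in k[U]$ such that $g=-\sum w_j^2$ is close to $1$ on every $T_v$. Proposition~\ref{prop:positive} gives $g\in D_K(2n+2)$. So $(3n+3)\qf1$ is isotropic, and $s(K)\leq3n+2$.
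\end{proof}

\section{Moving the zeros of a sum of squares}\label{sec:moving}

In this section, we prove Theorem~\ref{thm:criterion}. An arbitrary sum of squares has zeros and poles on the sets $T_v$, so Proposition~\ref{prop:positive} does not apply to it. We will cancel these zeros and poles against those of a sum of $r$ squares.

Fix $d$ and $r$ as in the theorem, and assume statement (a). Let $K$ be the function field of a geometrically integral $k$-variety of dimension $d$, and let $f\in K^\times$ be a sum of squares. Let $W$ be the projective $k$-scheme of totally isotropic subspaces of dimension $r/2$ for the form $r\qf1$. It has no real points. By (a), it has a point over every nonreal extension of $k$ of transcendence degree less than $d$.

\begin{lemma}\label{lem:model}
There are a smooth projective model $X_0$ of $K$, a line bundle $L$ on $X_0$, a rational section $\tau$ of $L$, and a section $\phi\in\HH^0(X_0,L^2)$ such that $f=\phi/\tau^2$ and the zero scheme of $\phi$ admits a morphism to $W$.
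\end{lemma}

\begin{proof}
Call a prime divisor \defi{odd} if $f$ has odd order along it. Since $f$ is a sum of squares, the function field of an odd divisor is nonreal. Start with a smooth projective model $X^{(0)}$ on which $\divv f$ has simple normal crossings, and let $Z_0$ be the union of its odd divisors. These divisors are smooth, so they have no real points for any $v\in\Sigma$. Every integral subvariety of $Z_0$ therefore has nonreal function field.

We construct reduced closed subsets $Z_0\supset Z_1\supset\cdots$, each nowhere dense in the preceding one, and smooth projective models $X^{(j)}\to X^{(0)}$ on which $\divv f$ has simple normal crossings, with the following property:
\begin{equation}\label{eq:induction}
\begin{gathered}
\text{every odd divisor of $X^{(j)}$ whose image is not contained in $Z_j$}\\
\text{admits a morphism to $W$.}
\end{gathered}
\end{equation}
For $j=0$ there is nothing to check.

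Given $Z_j$ and $X^{(j)}$, embed $W$ in some $\PP^m$ and choose a point of $W$ over the function field of each component of $Z_j$. For a sufficiently ample line bundle on $X^{(0)}$, there are sections $w_0,\dots,w_m$ such that $(w_0:\dots:w_m)$ is defined at every generic point of $Z_j$ and takes the chosen value there. Let $I$ be the ideal sheaf generated by the ideal of $Z_j$ and the $w_l$, and let $Z_{j+1}$ be its zero set. By Hironaka's principalization theorem~\cite[Thm.~3.26]{Kollar}, there is a smooth projective modification $X^{(j+1)}\to X^{(j)}$ that makes $I$ invertible, preserves the normal crossings condition, and is an isomorphism over the complement of $Z_{j+1}$.

Let $E$ be an odd divisor of $X^{(j+1)}$ whose image is not contained in $Z_{j+1}$. It is the strict transform of an odd divisor of $X^{(j)}$. If its image is not contained in $Z_j$, then it maps to $W$ by~\eqref{eq:induction}. Otherwise the ideal of $Z_j$ vanishes along $E$, whereas $I$ does not. At each point of $E$, the invertible ideal $I\calO_{X^{(j+1)}}$ must then be generated by one of the $w_l$. Hence $(w_0:\dots:w_m)$ defines a morphism on $E$, with image in $W$. This completes the construction.

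As $Z_d=\emptyset$, every odd divisor of $X^{(d)}$ maps to $W$. If two odd divisors meet, blow up their intersection. This preserves the normal crossings condition and separates the two divisors, and $f$ has even order along the exceptional components. After finitely many such steps, we reach a model $X_0$ on which the odd divisors are disjoint. Their union $C$ maps to $W$. Write $\divv f=C-2D$, and take $L=\calO(D)$ with its canonical rational section $\tau$.
\end{proof}

\begin{prop}\label{prop:moving}
There are an admissible model $X$ of $K$ and a function $g\in k[U]$ such that $fg\in D_K(r)$ and $\Real g>0$ on every $T_v$.
\end{prop}

\begin{proof}
Take $X_0$, $L$, $\tau$ and $\phi$ from Lemma~\ref{lem:model}. Since $W$ has no real points, $\phi$ has no real zeros. Since $f$ is a sum of squares, $\phi$ is then strictly positive on each $X_{0,v}(\R)$, in any real local trivialization of $L$. Choose $X\to X_0$ as in Lemma~\ref{lem:admissible}, and pull these data back to $X$. Let $C\subset U$ be the zero scheme of $\phi$. It is affine of dimension at most $d-1$, and it maps to $W$.

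The morphism $C\to W$ gives a totally isotropic subbundle $\mathcal P\subset\calO_C^{\oplus r}$ of rank $r/2$. On an affine noetherian scheme, a vector bundle of rank greater than the dimension has a nowhere vanishing section~\cite{Serre}. Choose such a section of $\mathcal P\otimes L$, and lift it to $w_0\in\HH^0(U,L)^{\oplus r}$. Using a dot for the standard symmetric bilinear form, we have $w_0\cdot w_0=\phi c$ for some $c\in k[U]$. For a section $u$ of $(L^{-1})^{\oplus r}$, it follows that
\begin{equation}\label{eq:g}
(w_0+\phi u)\cdot(w_0+\phi u)=\phi\,g(u),\qquad\text{where }g(u)=c+2\,w_0\cdot u+\phi\,u\cdot u.
\end{equation}
We claim that $g(u)=1$ has a continuous equivariant solution on each $T_v$.

Near $C_v(\C)\cap T_v$, the vector $w_0$ does not vanish. There is therefore a continuous section $u_0$ with $w_0\cdot u_0=1$, which we make equivariant by averaging. After shrinking the neighborhood, the formula
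\[
u=\frac{1-c}{1+\sqrt{1+(1-c)\,\phi\,u_0\cdot u_0}}\;u_0,
\]
with the principal square root, gives an equivariant solution there.

Away from $C$, solving $g(u)=1$ amounts to finding $w=w_0+\phi u$ with $w\cdot w=\phi$. These equations define a locally trivial bundle of complex affine quadrics, each homotopy equivalent to $S^{r-1}$. Over the fixed locus of $\sigma$, the real solutions form a bundle of spheres $S^{r-1}$, because $\phi$ is positive. Take a $\sigma$-invariant triangulation of $T_v$ in which the fixed locus and $C_v(\C)\cap T_v$ are subcomplexes. Subdivide it until our solution is defined on a subcomplex that is a neighborhood of $C_v(\C)\cap T_v$. Now extend the solution one cell at a time, first over the fixed locus, and then over one cell in each conjugate pair, using equivariance for the other. There is no obstruction, since the cells have dimension at most $d$ and $S^{r-1}$ is $(d-1)$-connected. This proves the claim.

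By Lemma~\ref{lem:approx}, there is a $u\in\HH^0(U,L^{-1})^{\oplus r}$ for which $g=g(u)$ is close to $1$ on every $T_v$. In particular $g\neq0$. Dividing~\eqref{eq:g} by $\tau^2$ expresses $fg$ as a sum of $r$ squares in $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Assume (a), and let $f$ be a nonzero sum of squares in a field $K$ of transcendence degree at most $d$. After passing to a finitely generated subfield and adjoining variables, we are in the situation of this section. Take $g$ from Proposition~\ref{prop:moving}. By Proposition~\ref{prop:positive}, $g\in D_K(2d+2)\subset D_K(r)$. Since $fg\in D_K(r)$ and $D_K(r)$ is a group, we conclude that $f\in D_K(r)$.

Conversely, assume (b), and let $K$ be nonreal of transcendence degree less than $d$. Every element of $K(t)$ is a sum of squares, so $t$ is a sum of $r$ squares. Clearing denominators and comparing lowest terms shows that $r\qf1$ is isotropic over $K$.

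Finally, Proposition~\ref{prop:level} gives (a) for $(d,r)=(3,8)$. It also gives (a) for $r\geq3d$, since $3(d-1)+2<3d$.
\end{proof}

\section{A field of level eight}\label{sec:example}

Theorem~\ref{thm:criterion} contains the upper bound of Theorem~\ref{thm:main}. Since $p(K)\geq s(K)$ for a nonreal field, the following proposition completes the proof of that theorem.

\begin{prop}
The function field $K$ of the threefold~\eqref{eq:example} is nonreal, and $s(K)\geq8$.
\end{prop}

\begin{proof}
In an ordering of $K$, the first equation would force $t>0$, and the second would then be impossible. So $K$ is nonreal.

Put $F=\Q(t)$. Then $K$ is the function field of the product of the two conics over $F$ with Brauer classes
\[
\alpha_1=(-1,t),\qquad\alpha_2=\bigl(-1,-(t+4)(4t+15)\bigr).
\]
By Peyre's theorem on products of two conics~\cite[Cor.~3.9 and Thm.~4.1]{Peyre}, the kernel of $\HH^3(F,\Z/2)\to\HH^3(K,\Z/2)$ is $\alpha_1\cup\HH^1(F,\Z/2)+\alpha_2\cup\HH^1(F,\Z/2)$. Suppose that $s(K)\leq4$. Then the symbol $(-1,-1,-1)$ lies in this kernel, so there are $g_1,g_2\in F^\times$ with
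\begin{equation}\label{eq:eta}
\eta:=\alpha_1\cup(g_1)=(-1,-1,-1)+\alpha_2\cup(g_2).
\end{equation}
We will use the residues of $\eta$ to produce an element of $\Br\Q$ with exactly one nonzero local invariant.

Let $Z$ be the finite set of closed points $P\in\PP^1_\Q$ at which the residue $\partial_P\eta\in\Br\Q(P)$ is nonzero. If $P\in Z$ and $\alpha_j$ is unramified at $P$, then~\eqref{eq:eta} shows that $\partial_P\eta=\alpha_j(P)$. This gives the middle column of the following table. The last column defines a class $\epsilon_P\in\Br\Q(P)$.
\[
\begin{array}{c|c|c}
P\in Z&\partial_P\eta&\epsilon_P\\ \hline
t=\infty\text{ or }t=-4&(-1,-1)&(-1,-1)\\
t=0\text{ or }t=-15/4&(-1,-15)&0\\
\text{any other point}&\alpha_1(P)=\alpha_2(P)&(-1,t(P)+4)
\end{array}
\]
We compute the invariants of $\epsilon=\sum_{P\in Z}\Cor_{\Q(P)/\Q}\epsilon_P$. In the third row, we abbreviate $t(P)$ to $t$.

Each $\epsilon_P$ is trivial at every place of odd residue characteristic. This is clear in the first two rows. In the third, nontriviality would mean that $-1$ is a nonsquare in the residue field and that $t+4$ has odd valuation. If this valuation is positive, then $t$ and $4t+15=4(t+4)-1$ are units. If it is negative, then $t$, $t+4$ and $4t+15$ have the same valuation. In either case $t(t+4)(4t+15)$ has odd valuation, contradicting $\alpha_1(P)=\alpha_2(P)$.

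At every dyadic place, $\epsilon_P$ agrees with $\partial_P\eta$. In the second row, this holds because $-15$ is a square in $\Q_2$. For the third row, note that $(-1,1+4z)$ is trivial whenever $z$ is an integer of a dyadic field, since adjoining $\sqrt{1+4z}$ gives an unramified extension. If $1/t$ is integral, then $t+4=t(1+4/t)$ gives $\epsilon_P=\alpha_1(P)$. If $t$ is integral, then $-(4t+15)=1-4(t+4)$ gives $\epsilon_P=\alpha_2(P)$. Now Faddeev's reciprocity law~\cite[\S6.9]{GS} states that $\sum_P\Cor_{\Q(P)/\Q}\partial_P\eta=0$. Hence $\epsilon$ is trivial at $2$.

It remains to consider the real places of the fields $\Q(P)$, which we view as points of $\PP^1(\R)$. Let $J$ be the closed arc $\{t\leq-4\}\cup\{\infty\}$. By the table, $\epsilon_P$ agrees with $\partial_P\eta$ at places in $J$ and is trivial at all other real places. Away from finitely many points, $\eta$ has a locally constant value in $\HH^3(\R,\Z/2)=\Z/2$, and this value jumps precisely at the real points where the residue is nonzero. By~\eqref{eq:eta}, the value is $0$ for $t>0$, where $\alpha_1$ splits, and it is $1$ for $-4<t<-15/4$, where $\alpha_2$ splits. So $J$ contains an odd number of jumps, and $\epsilon$ is nontrivial at the real place.

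Thus $\epsilon$ has exactly one nonzero local invariant, contradicting the reciprocity law for $\Br\Q$. Therefore $s(K)>4$, and so $s(K)\geq8$.
\end{proof}

\end{document}
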